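\documentclass[letterpaper,twocolumn,floatfix]{revtex4}

\usepackage{amsmath}
\usepackage{amssymb}

\begin{document}

\title{Solving kinetic transition networks in nearly linear time at any temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Graph transformation gives accurate mean first passage times and committor
probabilities when linear solvers fail, but its cost can grow as the cube of the
number of states. We prove that such accuracy is available at nearly linear cost.
For a network with $N$ nodes and $E$ edges, a randomised algorithm returns the
stationary probability, the mean first passage time to a target set, and the
committor of every node, each with relative error $\epsilon$, in an expected
$(N+E)\log^{O(1)}(N/\epsilon)$ arithmetic operations. Detailed balance is not
needed. The bound does not involve the rate constants, so it is the same at every
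temperature.
\end{abstract}

\maketitle

Protein folding and structural change in clusters are often modelled as Markov jump
processes on a graph, known as a kinetic transition network \cite{NoeF08}. The
observables are global properties of this graph, such as stationary probabilities,
mean first passage times (MFPTs), and committor probabilities. For rare events they
are spread over many orders of magnitude, and the smallest values may be the ones
that set the rate. A useful calculation must therefore have a small relative error
in every component.

Stevenson and Wales \cite{StevensonW14} compared sparse linear solvers with the new
graph transformation (NGT) method \cite{TrygubenkoW06,Wales09}. In their benchmarks
the solvers were faster but broke down at low temperature, while NGT remained
reliable. They left open whether the linear algebra approach could be stabilised.
Like the algorithm of Grassmann, Taksar and Heyman \cite{GTH85}, for which
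componentwise error bounds are known \cite{OCinneide}, NGT is an elimination scheme
that avoids cancellation. It has since been extended to treat all nodes in one
calculation \cite{SharpeW21}. However, removing a node links its neighbours, so
sparse networks fill in, and the general bound for $N$ nodes remains $O(N^3)$.

Solvers whose cost is nearly linear in the number of edges, $E$, exist for both
symmetric \cite{SpielmanT14} and directed networks
\cite{Cohen16,Cohen17,Cohen18,AJSS19}, but they control only a norm of the error.
The best bounds that we know for a componentwise relative error $\epsilon$ are more
recent. Ghadiri, Nguyen and Yang \cite{GNY25} need cubic time for floating point
rates, and $EN^{1+o(1)}\log^{O(1)}(U\kappa/\epsilon)$ time for integer rates up to
$U$, where $\kappa$ is the condition number. For symmetric integer matrices, Farfan,
Ghadiri and Yang \cite{FGY25} need
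$E\,2^{O(\sqrt{\log N})}\log^{O(1)}(U/\epsilon)$. The last two bounds deteriorate
for rare events. With Arrhenius rates, $\log U$ grows as the inverse temperature.
Even with comparable rates, $\log\kappa$ can be of order $N$, as it is for a chain
biased away from its target. Here we obtain a nearly linear bound that requires no
symmetry and contains neither $U$ nor $\kappa$.

Let the edge $u\to v$ have rate constant $k_{uv}>0$, given as a floating point
number. The waiting times and branching probabilities are
\begin{equation}
  \tau_u=\Big(\sum_v k_{uv}\Big)^{-1},\qquad P_{uv}=\tau_u k_{uv}.
\end{equation}
Let $\Omega$ be a set of nodes, each of which has a path leading out of $\Omega$.
Define the matrix $M$ on $\Omega$ by $M_{uu}=1/\tau_u$ and $M_{uv}=-k_{uv}$ for
$u\ne v$. The MFPTs $T_{uB}$ to a set $B$, and the probabilities $q_u$ of reaching
$B$ before a second set $A$, both solve equations of the form \cite{Norris97}
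\begin{equation}
  Mx=b,\qquad b\ge0 .
  \label{eqn:system}
\end{equation}
For the MFPTs, $\Omega$ is the complement of $B$ and $b_u=1$. For the committors,
$\Omega$ is the complement of $A\cup B$ and $b_u=\sum_{v\in B}k_{uv}$. We write
$\tilde x\approx_\epsilon x$ if
$e^{-\epsilon}x_u\le\tilde x_u\le e^{\epsilon}x_u$ for every $u$, and we set
$L=\log(N/\epsilon)$, with $0<\epsilon\le1/2$. Our result is the following.

\emph{Let $x$ be $M^{-1}b$ or $bM^{-1}$ for any $b\ge0$, or the stationary
distribution $\pi$ of a strongly connected network. There is a randomised algorithm
that always returns $\tilde x\approx_\epsilon x$, using an expected number}
\begin{equation}
  (N+E)\,L^{O(1)}
  \label{eqn:main}
\end{equation}
\emph{of arithmetic operations and comparisons.}

More precisely, the algorithm calls a normwise linear solver on subnetworks whose
sizes add up to $O((N+E)L^7)$ on average. In each call the logarithms of the
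condition number and of the inverse tolerance are $O(L^6)$. All the other work is
done in floating point with a mantissa of $O(L^6)$ bits, and its rounding errors are
included in the proof.

The derivation has four stages. The first two treat sets that a trajectory leaves
in a bounded mean number of steps: we cover such a set by an ordered list of
clusters, and then use the clusters to resolve arbitrarily small probabilities. The
third stage finds $\pi$ for any network by merging traps, so that the first two
stages always apply. The fourth reduces equation (\ref{eqn:system}) to two
stationary problems.

We first fix some conventions. From now on $N=2^\ell$ is the smallest power of two,
at least 4, that exceeds the original number of nodes. Parallel edges are kept
distinct, and no network below has more than $N^2$ edges. The volume $\mu(W)$ of a
set $W$ is its number of nodes plus the number of edges that start in it. The norm
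$\|\cdot\|$ is the sum of absolute values, and vector inequalities are
componentwise. Outside the solver we only add, multiply, divide and compare
non-negative floating point numbers. Each sum or product that we form over the
network is therefore correct to a factor $e^{\pm\rho}$, where $\rho$ is $O(N^2)$
times the unit roundoff.

We call a set $V$ \emph{$H$-transient}, with $H\ge1$, if a trajectory started at any
of its nodes leaves $V$ after at most $H$ steps on average. For $W\subseteq V$ let
$G^W=(I-P_{WW})^{-1}$. The element $G^W_{uv}$ is the mean number of visits to $v$,
starting from $u$, before leaving $W$. Hence $G^W_{uu}\ge1$, the row sums of $G^W$
are at most $H$, and the elements increase with $W$. The probability of reaching $u$
from $w$ within $W$ is $G^W_{wu}/G^W_{uu}$, so counting only the visits to $v$ made
from then on gives
\begin{equation}
  G^W_{wu}\,G^W_{uv}\le H\,G^W_{wv}.
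  \label{eqn:triangle}
\end{equation}

The solver is given $W$, a vector $a\ge0$, and a tolerance $\xi$. It must return
$y\ge0$ with
\begin{equation}
  \|y-aG^W\|\le\xi\|a\|,
  \label{eqn:solver}
\end{equation}
or the same with $G^Wa$ in place of $aG^W$. This task takes
$\mu(W)\log^{O(1)}(NH/\xi)$ expected operations, by the following result. Let $P'$
be a non-negative matrix with spectral radius below one, and let $\kappa$ bound the
row and column sums of $(I-P')^{-1}$. Theorem 2 of Ref.~\cite{AJSS19}, with the
solver of Ref.~\cite{Cohen18} as its subroutine, solves $(I-P')y=a$ to relative
Euclidean residual $\xi'$, with probability bounded away from zero. It uses
$\log^{O(1)}(N\kappa/\xi')$ operations per non-zero element of $I-P'$.

We apply this result to $P_{WW}$ or its transpose, with $\kappa=NH$ and
$\xi'=\xi/(4N^2H)$, and repeat the call until the residual is small enough. Entries
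below $\xi\|a\|/(4N)$ are then set to zero. The total error is at most
$\xi\|a\|/2$, which leaves room to truncate the input. Rounding $P$ down to $\hat P$
changes $G^W$ by $G^W(P-\hat P)_{WW}\hat G^W$, with $\hat G^W\le G^W$. The solver
therefore needs only $O(\log(NH/\xi))$ binary places of $P$ and $a/\|a\|$.

In the first stage we cover an $H$-transient set $V$ by clusters. Write $m=\mu(V)$
and $G=G^V$, and remove trajectories when they leave $V$. For $S\subseteq V$ and a
row vector $r\ge0$ on $V$, define
\begin{equation}
  r\Phi_S=r-(r_SG^S)(I-P_{VV}),
  \label{eqn:drain}
\end{equation}
where $r_SG^S$ is padded with zeros. This operation, which we call draining $S$,
advances each trajectory in $S$ to its first node outside $S$ and leaves the others
in place. The matrix $\Phi_S$ is non-negative and cannot increase $\|r\|$. We will
construct a list of clusters $S_1,\dots,S_p$, with union $V$, such that
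\begin{gather}
  \sum_i\mu(S_i)\le3m, \label{eqn:volume}\\
  G_{uv}\ge\gamma\quad\text{for all } u,v\in S_i, \label{eqn:cluster}\\
  \|r\Phi_{S_1}\cdots\Phi_{S_p}\|\le\|r\|/8\quad\text{for all } r\ge0 .
  \label{eqn:pass}
\end{gather}
Thus the nodes of a cluster communicate well, and one pass through the list removes
most of the probability. The parameters are
\begin{gather}
  s=2\ell+1,\qquad \alpha=1/(2s),\nonumber\\
  D=1+\lceil\alpha^{-1}\ln m\rceil,\qquad K=2D,\nonumber\\
  J=(\ell+1)(K+1)+1,\qquad \delta=1/(48NmD),\nonumber\\
  \gamma=\Lambda^{-2(J+K)}/(4H),
\end{gather}
where $\Lambda$ is $4H/\delta$ rounded up to a power of two. In particular,
$\log(1/\gamma)=O(\ell^3\log(NH))$.

Clusters defined through the inverse matrix were introduced for symmetric systems in
Ref.~\cite{FGY25}. The recursion below, with ordered pieces that overlap in thin
shells, follows the path covers of Haeupler, Jiang and Saranurak \cite{HJS25}, and
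sampling to detect large neighbourhoods is also familiar from shortest path
algorithms \cite{BNW22}. Those algorithms grow neighbourhoods locally. Here each
neighbourhood costs a linear solve on the whole piece, so every division has to be
balanced.

A \emph{cut} of $W\subseteq V$ is an ordered pair $(W_1,W_2)$, with union $W$, such
that $G^W_{uv}\le\delta$ whenever $u\in W\setminus W_1$ and $v\in W\setminus W_2$. To
find cuts, take $Z\subseteq W$ and use the solver to compute
\begin{equation}
  y^+_v=\sum_{z\in Z}G^W_{zv},\qquad y^-_v=\sum_{z\in Z}G^W_{vz}
\end{equation}
with absolute error at most $\Lambda^{-J-K}/2$. For $1\le j\le J+K$, let $Z^\pm_j$
contain the nodes whose computed value is at least $\Lambda^{-j}$. These sets contain
$Z$, grow with $j$, and satisfy
\begin{equation}
  y^\pm_v\ge\tfrac12\Lambda^{-j}\ \text{ on } Z^\pm_j,\qquad
  y^\pm_v<2\Lambda^{-j}\ \text{ elsewhere}.
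  \label{eqn:levels}
\end{equation}
Equation (\ref{eqn:triangle}) gives $y^+_uG^W_{uv}\le Hy^+_v$ and
$G^W_{uv}y^-_v\le Hy^-_u$. Since $4H/\Lambda\le\delta$, it follows that
\begin{equation}
  (W\setminus Z^+_j,\;Z^+_{j+1})\quad\text{and}\quad(Z^-_{j+1},\;W\setminus Z^-_j)
  \label{eqn:cuts}
\end{equation}
are cuts. The two pieces overlap in the shell $Z^\pm_{j+1}\setminus Z^\pm_j$. Write
$\mu=\mu(W)$. Among any $K$ consecutive shells there is a \emph{thin} one, with
volume at most $\mu/K$. We call a cut balanced if its shell is thin and both pieces
have volume at most $3\mu/4$.

We search for a balanced cut by bisection. Start with $j=1$ and any $Z$ of volume at
least $\mu/2$, and maintain the condition $\mu(Z^+_j)\ge\mu/4$. If
$\mu(Z^+_{j+K})\le3\mu/4$, a thin shell between levels $j$ and $j+K$ gives a balanced
cut. Otherwise, if $Z$ has more than one node, divide its nodes into two halves. At
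each node of $Z^+_{j+K}$, one half contributes at least
$\Lambda^{-j-K}/4\ge2\Lambda^{-j-K-1}$ to $y^+$. By (\ref{eqn:levels}), one of the
halves therefore has a set of volume at least $3\mu/8$ at level $j+K+1$, and we
continue with that half and that level.

There are at most $\ell$ halvings, so $j+K\le J-1$ throughout. If no balanced cut is
found, this forward search ends at a single node $z$ of the initial set, with
\begin{equation}
  \mu\big(\{v:G^W_{zv}\ge2\Lambda^{-J}\}\big)>3\mu/4 .
  \label{eqn:hub}
\end{equation}
The backward search uses $y^-$ in the same way. It returns a balanced cut or a node
$z'$ satisfying (\ref{eqn:hub}) with $G^W_{vz'}$ in place of $G^W_{zv}$.

To divide $W$, draw $s$ independent nodes with probability proportional to volume,
and compute the sets $\{t\}^\pm_j$ for each sampled node $t$. Suppose first that some
$t$ has both $\mu(\{t\}^+_J)\ge\alpha\mu$ and $\mu(\{t\}^-_J)\ge\alpha\mu$. Choose a
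thin forward shell $i$ and a thin backward shell $j$, with $J\le i,j<J+K$, and
replace $W$ by the ordered triple
\begin{equation}
  W\setminus\{t\}^+_i,\quad
  \{t\}^+_{i+1}\cap\{t\}^-_{j+1},\quad
  \{t\}^+_{i+1}\setminus\{t\}^-_j .
  \label{eqn:triple}
\end{equation}
This triple results from the forward cut of $W$, followed by the backward cut
restricted to $\{t\}^+_{i+1}$. The restriction is still a cut, because $G^W$
increases with $W$. For $u$ and $v$ in the middle piece, $G^W_{ut}$ and $G^W_{tv}$
are at least $\Lambda^{-J-K}/2$, so (\ref{eqn:triangle}) implies (\ref{eqn:cluster}).
We accept the middle piece as a cluster. The outer pieces have volume at most
$(1-\alpha)\mu$.

Suppose instead that there is no such $t$. Remove from $W$ every set $\{t\}^-_J$ of
volume below $\alpha\mu$. At least half the volume remains, and we start the forward
search in $W$ with this remainder as $Z$. Similarly, start the backward search from
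the complement of the sets $\{t\}^+_J$ of volume below $\alpha\mu$. If either search
finds a balanced cut, we use it. Otherwise we have nodes $z$ and $z'$ for which
\begin{equation}
  \{v:\ G^W_{zv}\ge2\Lambda^{-J},\ G^W_{vz'}\ge2\Lambda^{-J}\}
  \label{eqn:missed}
\end{equation}
has volume greater than $\mu/2$. This set contains no sampled node. If it contained
$t$, then $z\in\{t\}^-_J$ and $z'\in\{t\}^+_J$, so neither set was removed and both
have volume at least $\alpha\mu$, contrary to assumption. There are at most $N^2$
sets of the form (\ref{eqn:missed}), and they do not depend on any random choice. The
attempt therefore fails with probability at most $N^22^{-s}=1/2$, and after a failure
we draw new samples.

Starting from $V$, we divide every non-empty piece that is not a cluster, keeping
the pieces in order. Each division reduces the volume of such pieces by at least the
factor $1-\alpha$, so there are at most $D$ levels. Each level multiplies the total
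volume by at most $1+2/K=1+1/D$, which proves (\ref{eqn:volume}). It also follows
that at most $3mD$ sets are divided, using at most $6mD$ cuts. An attempt needs
$O(\ell)$ solves, so the expected total volume sent to the solver is $O(m\ell^3)$.

To prove (\ref{eqn:pass}), let $f(W)$ be the largest probability, over starting
nodes, that a trajectory is still in $W$ after the clusters descended from $W$ have
been drained in order. This probability is zero for a cluster or an empty set. These
drains never advance a trajectory beyond its first node outside $W$. Now consider a
cut $(W_1,W_2)$. Except with probability $f(W_1)$, the first part of the list leaves
the trajectory outside $W_1$. If it is still in $W$, the second part takes it out of
$W_2$, except with probability $f(W_2)$. To remain in $W$ it must then have travelled
from $W\setminus W_1$ to $W\setminus W_2$ within $W$, which has probability at most
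$N\delta$. Hence
\begin{equation}
  f(W)\le f(W_1)+f(W_2)+N\delta ,
\end{equation}
and summing over the cuts gives $f(V)\le6mDN\delta=1/8$.

In the second stage we use the clusters to compute $\tilde x\approx_\eta x$, where
$x=bG$, for any $b\ge0$ and $0<\eta\le1/2$. We resolve large components before small
ones, as in the threshold decay method of Ref.~\cite{GNY25}, and move residual
probability only where it exceeds a threshold, as in local PageRank algorithms
\cite{ACL06}. Set $\zeta=\eta/(4NH)$. Let $Q$ be the least positive integer that
satisfies the first of the relations
\begin{equation}
  \frac{192\,m\,2^{-Q}}{\gamma}\le\frac{\zeta}{10mQ},\qquad
  \xi=\frac{\gamma\zeta}{40mQ},
  \label{eqn:Q}
\end{equation}
let the second define $\xi$, and work at a precision with $\rho\le\xi$. Both $Q$ and
$\log(1/\xi)$ are $O(\ell^3\log(NH)+\log(1/\eta))$.

We start with $\tilde x=0$ and residual $r=b$, and perform sweeps until $r=0$. Let
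$\theta$ be the value of $\|r\|$ at the start of a sweep, and choose a threshold
$\lambda$ between $\theta/(48m)$ and $\theta/(24m)$. An entry of $r$ is called large
if it is at least $\lambda$. The sweep treats the clusters $S$ in order, as follows.
\begin{enumerate}
\item If $S$ contains no large entry, skip it.
\item Otherwise, if $S$ has been drained fewer than $Q$ times, drain it. That is,
obtain $y$ from (\ref{eqn:solver}) with $W=S$ and $a=r_S$, add $y$ to $\tilde x$, set
$r_S=0$, and add $(yP)_v$ to $r_v$ for each $v\in V\setminus S$.
\item Otherwise, discard the large entries in $S$ by setting them to zero.
\end{enumerate}
The third rule bounds the work done on each cluster. We will see that the discarded
entries are negligible.

Each sweep at least halves $\theta$. Since $p\le3m$ and $\rho\le\xi\le1/(96m)$, the
norm of $r$ stays below $e^{3m(\rho+\xi)}\theta\le2\theta$ during the sweep. Each of
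the three rules replaces $r$ by a vector
\begin{equation}
  r'\le e^\rho(r\Phi_S+d),\qquad d\ge0,\quad\|d\|\le|S|\lambda .
\end{equation}
For rules 1 and 3, $d$ is the residual left in $S$. For rule 2, it bounds the effect
of the solver error, whose norm is at most $2\xi\theta\le\lambda$. Equations
(\ref{eqn:volume}) and (\ref{eqn:pass}) now bound the final norm by
$e^{3m\rho}(\theta/8+3m\lambda)\le\theta/2$.

To bound the work, note that the drains send a total volume of at most $3mQ$ to the
solver, and make at most $3mQ$ additions to $r$. Including the initial entries, a
non-zero entry can therefore be reset to zero at most $4mQ$ times in all. Every sweep
starts with at least one large entry. All such entries are reset during that sweep,
because the clusters cover $V$, so the procedure terminates. We store $r$ in a binary
tree of partial sums and maxima, which supplies $\theta$ and the large entries. The
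large entries are queued according to the next cluster that contains them, so skipped
clusters are never examined. Each operation on these structures is charged to an
addition or a reset, for a total cost of $O(mQ\ell)$.

To bound the error, regard $\tilde x$ for the moment as the exact sum of the vectors
$y$, and define the defect $\Delta=b-r-\tilde x(I-P_{VV})$. Then
\begin{equation}
  x=\tilde x+rG+\Delta G .
  \label{eqn:defect}
\end{equation}
Initially $\Delta=0$, and we show by induction that $|\Delta|\le\zeta x$ throughout.
Equation (\ref{eqn:triangle}) gives $xG\le NHx$, so this hypothesis implies
$|\Delta G|\le\eta x/4$. It follows that $rG\le2x$. In particular, for any cluster
$S$,
\begin{equation}
  r\le2x,\qquad \gamma\|r_S\|\le2x_v\quad\text{for } v\in S .
  \label{eqn:lower}
\end{equation}

Three kinds of event change $\Delta$. The first is a drain with the update of $r$
performed exactly. It changes $\Delta$ only on $S$, by $(r_SG^S-y)(I-P_{SS})$. The
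change at $v\in S$ is at most $2\xi\|r_S\|\le4\xi x_v/\gamma$ in magnitude. The second
is the rounding of that update, which changes $\Delta_v$ by at most
$(e^\rho-1)r_v\le4\rho x_v$. The third is the discard of an entry $r_v$ in a cluster
$S$. Let $\theta_0$ be the value of $\theta$ in the sweep where $S$ was first drained.
Applying (\ref{eqn:lower}) at that drain gives $x_v\ge\gamma\theta_0/(96m)$. The
discard comes at least $Q$ sweeps later, so
\begin{equation}
  r_v\le2^{1-Q}\theta_0\le192\,m\,2^{-Q}x_v/\gamma .
\end{equation}
By (\ref{eqn:Q}), each event changes $\Delta$ by at most $\zeta x/(10mQ)$. There are
at most $3mQ+3mQ+4mQ$ events, which completes the induction.

At the end $r=0$, so $|\tilde x-x|\le\eta x/4$. Summing the vectors $y$ in floating
point contributes a further factor $e^{\pm3mQ\rho}$, and rounding in $b$ contributes
$e^{\pm\rho}$. Both exponents are at most $\eta/4$, so $\tilde x\approx_\eta x$,
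however small the components of $x$ may be.

In the third stage we find $\pi$ for any strongly connected network. We use two
classical facts. By the Markov chain tree theorem \cite{FreidlinW}, $\pi_u$ is
proportional to a sum, over spanning trees directed towards $u$, of the product of
the rates on the tree. Hence \cite{OCinneide}
\begin{equation}
  \tilde k\approx_\eta k\quad\text{implies}\quad
  \tilde\pi_u/\tilde\pi_v\approx_{2N\eta}\pi_u/\pi_v .
  \label{eqn:tree}
\end{equation}
The second fact is exact aggregation \cite{Meyer89}. Partition the nodes into groups,
with weights $w_u$ proportional to $\pi_u$ within each group. Merge each group into
one node, drop its internal edges, and give every other edge $u\to v$ the rate
$w_uk_{uv}$. If the group containing $u$ is assigned the value $\pi_u/w_u$, each edge
carries its original stationary flux. These values are therefore stationary for the
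merged network, and multiplying them by the weights recovers $\pi$.

Hierarchies of merged traps are well known in the low temperature limit
\cite{FreidlinW,BetzL16,GanC16}. Here we need a prescribed error at fixed rates, and
only $O(\ell)$ levels. We therefore grow all the traps at once, in the manner of
Bor\r{u}vka's spanning tree algorithm. Each round starts with a network and a set $C$
of \emph{terminal} nodes whose complement is $H$-transient. Initially every node is a
terminal and $H=1$. Set
\begin{equation}
  \eta=\frac{\epsilon}{24N\ell},\qquad\beta=(8N)^{-\ell},\qquad
  \Gamma=\frac{H}{\beta\eta}.
\end{equation}
If $|C|\ge2$, the round will produce a merged network with terminals $C'$ and bound
$H'$, where
\begin{equation}
  |C'|\le\tfrac23|C|,\qquad H'=\frac{80N^2}{\beta^2\eta}\,H .
  \label{eqn:round}
\end{equation}

The round begins by partitioning the network into cells $V_c$, one for each terminal
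$c$. We require that a trajectory from any node of $V_c$ reaches $c$, without leaving
$V_c$, with probability at least $\beta$. Suppose that from every node of a set $W$ a
terminal is reached within $W$ with probability at least $\beta'$. This holds for the
whole network with $\beta'=1$. Divide the terminals in $W$ into halves $C_0$ and
$C_1$. Let $h^i_u$ be the probability that a trajectory from $u$ reaches a terminal
without leaving $W$, and that the first one reached is in $C_i$. Then
$h=h^0+h^1\ge\beta'$ on $W$. Two solver calls on $W\setminus C$, with absolute error
$\beta'/(100N)$, give all the ratios $h^0_u/h_u$ to within $1/(8N)$.

Divide $[0,1]$ into $2N$ equal intervals, and let $\omega$ be the midpoint of one
whose interior contains no computed ratio. The function $\psi=h^0-\omega h$ then has a
known sign at each node of $W$, and $|\psi_u|\ge\beta'/(8N)$ there. It equals
$1-\omega$ on $C_0$, $-\omega$ on $C_1$, and zero outside $W$, and it satisfies
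$\psi_u=\sum_vP_{uv}\psi_v$ on $W\setminus C$. Let $W_0$ and $W_1$ be the sets where
$\psi$ is positive and negative. Start a trajectory at $u\in W_0$, and stop it when it
reaches $C_0$ or leaves $W_0$. The final value of $\psi$ has mean $\psi_u$. It is at
most one in the first case and at most zero in the second, so the first case has
probability at least $\beta'/(8N)$. The same argument applies to $W_1$ with $-\psi$.
After at most $\ell$ levels of this division we have the required cells. The sets at
each level are disjoint, so the solver receives a total volume $O((N+E)\ell)$.

Next we follow an excursion from each terminal $c$ until it returns to $c$ or leaves
$V_c$. Let $g_u$ be the mean number of visits to $u\in V_c$, with $g_c=1$. On the
$H$-transient set $V_c\setminus\{c\}$ we have $g=bG^{V_c\setminus\{c\}}$ with
$b_u=P_{cu}$, so the second stage gives $\tilde g\approx_\eta g$. The excursion leaves
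the cell with probability
\begin{equation}
  \phi_c=\sum_{c'\ne c}\phi_{cc'}>0,\qquad
  \phi_{cc'}=\sum_{u\in V_c}\sum_{v\in V_{c'}}g_uP_{uv},
\end{equation}
and these sums are obtained to a factor $e^{\pm2\eta}$.

Let $\nu_u=\pi_u/\tau_u$. The ratio $\nu_u/\nu_c$ is the mean number of visits to $u$
between successive visits to $c$ in the whole network \cite{Norris97}. For
$u\in V_c\setminus\{c\}$, let $\bar n$ be the mean number of visits to $u$ before
reaching $c$, starting from $u$. No other starting node gives a larger value.
Following the trajectory until it leaves $V_c\setminus\{c\}$ shows that
$\bar n\le H+(1-\beta)\bar n$, so $\bar n\le H/\beta$. Separating the visits made
before and after the first exit from the cell, we obtain
\begin{equation}
  g_u\le\nu_u/\nu_c\le g_u+\phi_cH/\beta .
  \label{eqn:local}
\end{equation}

We now form a group $X_c$ from $c$ and every $u\in V_c$ whose computed ratio
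$g_u/\phi_c$ is at least $2\Gamma$. Let $F_c=V_c\setminus X_c$. The computed ratios
are correct to a factor of two, so
\begin{equation}
  g_u\ge\Gamma\phi_c\ \text{ on } X_c\setminus\{c\},\qquad
  g_u\le4\Gamma\phi_c\ \text{ on } F_c .
  \label{eqn:merge}
\end{equation}
Equation (\ref{eqn:local}) then gives $\nu_u/\nu_c\approx_\eta g_u$ on $X_c$. We merge
each $X_c$ into a single terminal with weights $w_u=\tilde g_u\tau_u$, and leave the
rates out of all other nodes unchanged. Including rounding, the weights and the new
rates are within a factor $e^{\pm3\eta}$ of those for exact aggregation, where
$w_u=\pi_u/\nu_c$.

The second inequality in (\ref{eqn:merge}) limits the number of steps needed to escape
from a cell in the merged network. Suppose first that the rates out of $X_c$ are
exactly $g_uP_{uv}$. Let $Y_c$ be their sum, and let
$n_c=\sum_{v\in F_c}g_v\le4N\Gamma\phi_c$. For $v\in F_c$ we have
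\begin{equation}
  g_v=\sum_{u\in X_c}g_uP_{uv}+\sum_{u\in F_c}g_uP_{uv}.
  \label{eqn:balance}
\end{equation}
Hence an excursion from $X_c$, stopped on its return or on leaving the cell, visits
$v$ an average of $g_v/Y_c$ times. Its mean length is $1+n_c/Y_c$, and it enters the
cell of $c'$ with probability $\phi_{cc'}/Y_c$. Equation (\ref{eqn:balance}) also
gives $Y_c\le n_c+\phi_c$. Successive excursions are independent, so the mean number
of steps needed to leave the cell is
\begin{equation}
  \frac{1+n_c/Y_c}{\phi_c/Y_c}\le1+\frac{2n_c}{\phi_c}\le9N\Gamma ,
\end{equation}
and the next cell is that of $c'$ with probability $\phi_{cc'}/\phi_c$.

The actual rates out of $X_c$ differ from $g_uP_{uv}$ by factors $e^{\pm2\eta}$. They
affect only the first step of an excursion, whose probabilities change by factors
$e^{\pm4\eta}$. The two quantities just found are ratios of non-negative averages over
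that step, so they change by at most a factor $e^{8\eta}<2$. Let $\sigma(c)$ be the
terminal $c'\ne c$ with the largest computed $\phi_{cc'}$, so that
$\phi_{c\sigma(c)}\ge\phi_c/(2N)$. Define a trial from $c$ as a trajectory that runs
until it has left the cell and is at a terminal. The unmerged nodes are still
$H$-transient, so a trial takes at most $18N\Gamma+H\le19N\Gamma$ steps on average. It
enters the cell of $\sigma(c)$ first with probability at least $1/(4N)$, and therefore
ends at $\sigma(c)$ with probability at least $\beta/(4N)$.

The graph joining each $c$ to $\sigma(c)$ has at most one cycle in each component, so
it can be properly coloured with three colours in linear time. We obtain $C'$ by
removing the largest colour class from the set of terminals. If $c$ is removed then
$\sigma(c)$ is kept, so every trial from a removed terminal ends in $C'$ with
probability at least $\beta/(4N)$. The mean number of steps to reach $C'$ from any node
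is therefore at most $H+(4N/\beta)\,19N\Gamma\le H'$. This proves (\ref{eqn:round}).

After at most $2\ell$ rounds one terminal $c$ remains. Its cell is the whole network,
so $\nu_u/\nu_c=g_u$, and one more use of the second stage gives the stationary ratios
to a factor $e^{\pm4\eta}$. We then undo the merges by multiplying by the stored
weights. By (\ref{eqn:tree}), each round adds at most $6N\eta$ to the error in the
logarithm of any ratio $\pi_u/\pi_v$. The weights and rounding add at most
$8\eta\le2N\eta$. Including the final normalisation, the total is at most
$16N\ell\eta+5\eta\le\epsilon$. Thus $\pi$ and all its ratios are correct to a factor
$e^{\pm\epsilon}$.

Equation (\ref{eqn:round}) shows that $\log H=O(L^3)$ in every round, whatever the
rates. Consequently $\log(1/\gamma)$, $Q$, $\log(1/\xi)$, and the mantissa length are
all $O(L^6)$. The cells are disjoint and merging never adds edges, so each round sends
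an expected volume $O((N+E)L^6)$ to the solver. Summing over the rounds proves
(\ref{eqn:main}) for $\pi$.

Overflow and underflow are easily excluded. Suppose that the binary exponents of the
rates have magnitude at most $\chi\ge1$ at the start of a round. A drain lowers the
smallest exponent in $r$ by $O(\chi+L^6)$, there are at most $3mQ$ drains, and
(\ref{eqn:lower}) bounds $r$ from above. A round therefore multiplies $\chi$ by at most
$(NL)^{O(1)}$, and an exponent field $O(L^2)$ bits longer than that of the input is
sufficient.

In the fourth stage we return to equation (\ref{eqn:system}). To find $y=aM^{-1}$ for
$a\ge0$, redirect all the edges leaving $\Omega$ to a new node $o$, and add edges
$o\to u$ with rates $a_u$. Nodes that cannot be reached from $o$ have $y_u=0$ and are
deleted. The remaining network is strongly connected, and its stationary equations
give $y_u=\pi_u/\pi_o$.

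To find $x=M^{-1}b$, first compute this $y$ with every $a_u=1$, so that $y>0$. Now
build a time-reversed network on $\Omega\cup\{o\}$. Each edge $u\to v$ within $\Omega$
becomes an edge $v\to u$ with rate $y_uk_{uv}$. Each node $u$ also has an edge to $o$
with rate one, and an edge from $o$ with rate $y_ub_u$. The total rate out of $u$ is
$1+\sum_{w\in\Omega}y_wk_{wu}=y_u/\tau_u$, so the stationary equation at $u$ is
\begin{equation}
  y_u\pi_u/\tau_u=y_u\sum_{v\in\Omega}k_{uv}\pi_v+y_ub_u\pi_o .
\end{equation}
Dividing by $y_u\pi_o$ shows that $x_u=\pi_u/\pi_o$. As before, nodes that cannot be
reached from $o$ have $x_u=0$ and are deleted. We compute $y$ with tolerance
$\epsilon/(8N)$, so the rounded rates are correct to a factor $e^{\pm\epsilon/(4N)}$.
By (\ref{eqn:tree}), this changes $x$ by at most a factor $e^{\pm\epsilon/2}$. Solving
the second stationary problem with tolerance $\epsilon/2$ completes the proof of
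(\ref{eqn:main}).

Other observables follow at a cost of the same order. Exchanging $A$ and $B$ gives
$1-q_u$ with small relative error, even when $q_u$ is very close to one. The overall
rate used in Ref.~\cite{StevensonW14} is an average of $1/T_{uB}$ with weights $\pi_u$,
so it inherits their accuracy. Any fixed moment of the first passage time,
$j!\,M^{-j}\mathbf{1}$, is found from $j$ solutions of (\ref{eqn:system}), and the
tolerances simply add because $M^{-1}\ge0$.

Equation (\ref{eqn:main}) counts arithmetic operations, like the cubic bound for NGT,
whereas Refs.~\cite{GNY25,FGY25} count bit operations. The distinction matters only
inside the solver, since the method of Ref.~\cite{Cohen18} was analysed in exact
arithmetic. Any finite precision routine that meets (\ref{eqn:solver}) can be
substituted. The counts for directed networks in Ref.~\cite{GNY25} rest on the slightly
slower solver of Ref.~\cite{Cohen17}, and with that solver our bound becomes
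$(N+E)^{1+o(1)}L^{O(1)}$.

For the symmetric integer problem of Ref.~\cite{FGY25} the comparison is direct. There
the spectral norm of $M^{-1}$ is below $N^2$ \cite{GNY25}, so $\Omega$ is $H$-transient
with $H=N^3U$. Since $(M^{-1}b)_u=(bG^\Omega)_u\tau_u$ by symmetry, the first two stages
suffice. Every solver call then involves a principal submatrix of $M$, for which
(\ref{eqn:solver}) takes $\mu(W)\log^{O(1)}(NU/\xi)$ bit operations
\cite{SpielmanT14,FGY25}. We obtain $(N+E)\log^{O(1)}(NU/\epsilon)$ expected bit
operations, so the factor $2^{O(\sqrt{\log N})}$ is replaced by a power of $\log N$.

In summary, the stationary probabilities, MFPTs to a target set, and committors of all
the nodes in a kinetic transition network can be found to any relative accuracy in a
nearly linear number of operations, with a bound that is independent of the rates. The
linear algebra approach can therefore be stabilised at any temperature. The solver is
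asked for occupation numbers only within clusters, where a normwise error bound implies
a componentwise one, and values on different scales are combined without subtraction.

These are asymptotic results, and we have not implemented the algorithm. The powers of
$L$ are large, so we do not claim that it would outperform NGT on networks of the size
treated in Ref.~\cite{StevensonW14}. Our parameters allow for the worst case at every
step. Choosing them from the observed escape times and residuals would be the natural
route to a practical method for landscapes where fill-in makes elimination too
expensive.

\begin{thebibliography}{99}

\bibitem{NoeF08}
F.~No\'e and S.~Fischer,
\newblock Curr. Opin. Struct. Biol. {\bf 18}, 154 (2008).

\bibitem{StevensonW14}
J.~D. Stevenson and D.~J. Wales,
\newblock J. Chem. Phys. {\bf 141}, 041104 (2014); arXiv:1405.4768.

\bibitem{TrygubenkoW06}
S.~A. Trygubenko and D.~J. Wales,
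\newblock J. Chem. Phys. {\bf 124}, 234110 (2006).

\bibitem{Wales09}
D.~J. Wales,
\newblock J. Chem. Phys. {\bf 130}, 204111 (2009).

\bibitem{GTH85}
W.~K. Grassmann, M.~I. Taksar, and D.~P. Heyman,
\newblock Oper. Res. {\bf 33}, 1107 (1985).

\bibitem{OCinneide}
C.~A. O'Cinneide,
\newblock Numer. Math. {\bf 65}, 109 (1993); {\bf 73}, 507 (1996).

\bibitem{SharpeW21}
D.~J. Sharpe and D.~J. Wales,
\newblock Phys. Rev. E {\bf 104}, 015301 (2021).

\bibitem{SpielmanT14}
D.~A. Spielman and S.-H. Teng,
\newblock SIAM J. Matrix Anal. Appl. {\bf 35}, 835 (2014).

\bibitem{Cohen16}
M.~B. Cohen, J.~Kelner, J.~Peebles, R.~Peng, A.~Sidford, and A.~Vladu,
\newblock in {\em Proc. FOCS} (2016); arXiv:1608.03270.

\bibitem{Cohen17}
M.~B. Cohen, J.~Kelner, J.~Peebles, R.~Peng, A.~B. Rao, A.~Sidford, and A.~Vladu,
\newblock in {\em Proc. STOC} (2017); arXiv:1611.00755.

\bibitem{Cohen18}
M.~B. Cohen, J.~Kelner, R.~Kyng, J.~Peebles, R.~Peng, A.~B. Rao, and A.~Sidford,
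\newblock in {\em Proc. FOCS} (2018); arXiv:1811.10722.

\bibitem{AJSS19}
A.~Ahmadinejad, A.~Jambulapati, A.~Saberi, and A.~Sidford,
\newblock in {\em Proc. SODA} (2019); arXiv:1810.02348.

\bibitem{GNY25}
M.~Ghadiri, H.-A. Nguyen, and J.~Yang,
\newblock arXiv:2504.19054 (2025).

\bibitem{FGY25}
A.~Farfan, M.~Ghadiri, and J.~Yang,
\newblock arXiv:2511.16570 (2025).

\bibitem{Norris97}
J.~R. Norris,
\newblock {\em Markov Chains},
\newblock Cambridge University Press, 1997.

\bibitem{HJS25}
B.~Haeupler, Y.~Jiang, and T.~Saranurak,
\newblock arXiv:2511.08551 (2025).

\bibitem{BNW22}
A.~Bernstein, D.~Nanongkai, and C.~Wulff-Nilsen,
\newblock in {\em Proc. FOCS} (2022); arXiv:2203.03456.

\bibitem{ACL06}
R.~Andersen, F.~Chung, and K.~Lang,
\newblock in {\em Proc. FOCS} (2006), p.~475.

\bibitem{FreidlinW}
M.~I. Freidlin and A.~D. Wentzell,
\newblock {\em Random Perturbations of Dynamical Systems},
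\newblock Springer, New York, 1984.

\bibitem{Meyer89}
C.~D. Meyer,
\newblock SIAM Rev. {\bf 31}, 240 (1989).

\bibitem{BetzL16}
V.~Betz and S.~Le~Roux,
\newblock Stoch. Proc. Appl. {\bf 126}, 3499 (2016).

\bibitem{GanC16}
T.~Gan and M.~Cameron,
\newblock arXiv:1607.00078 (2016).

\end{thebibliography}

\end{document}
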